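\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Generic non-existence of minimal graphs]{On generic non-existence in the Dirichlet problem for the minimal surface system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for minimal graphs fails to be solvable on every bounded domain, in every dimension $n\ge3$ and every codimension $m\ge2$. This includes the cases $n=3$ and $m=2$ not reached by Lawson and Osserman. On a $C^2$ domain non-existence is generic: the solvable boundary data are nowhere dense in $C^0$ and in each little H\"older space of exponent $\alpha<1$. The range of exponents is sharp, as we show that all data with small Lipschitz constant are solvable.
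\end{abstract}
\maketitle

\section{Introduction}

Let $\Om\subset\R^n$ $(n\ge2)$ be a nonempty bounded open set and let $\phi:\p\Om\to\R^m$ be continuous. The \textbf{Dirichlet problem} asks for a map $u\in C^0(\bar\Om;\R^m)$, locally Lipschitz in $\Om$ and equal to $\phi$ on $\p\Om$, whose graph is minimal in $\R^{n+m}$ (see Definition \ref{sol}). We call $\phi$ \textbf{solvable} if such a map exists.

For $m=1$ the answer is classical. By Jenkins--Serrin \cite{JS} and Bombieri--De Giorgi--Miranda \cite{BDM}, all continuous data on a $C^2$ domain are solvable exactly when the boundary is mean convex. Williams \cite{Wi} showed that data of small Lipschitz norm are solvable without any convexity.

For $m\ge2$, Lawson and Osserman \cite{LO} showed that all continuous data on a convex planar domain are solvable. They also proved that on the ball large multiples of a homotopically nontrivial $C^2$ map $S^{n-1}\to S^{m-1}$ are not solvable when $n>m$. Such maps exist only if $n\ge4$ and $m\ge3$.

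Their constructions have since been developed in several directions. Xu--Yang--Zhang \cite{XYZ} found data with infinitely many solutions, and Nie--Zhang \cite{NZ} proved that the associated cones are unstable. Zhang \cite{Z} extended the non-existence theorem to other data that cannot be filled in near their own image. Ding--Jost--Xin \cite{DJX} gave unsolvable data in codimension two on domains that are mean convex but not convex. Closest to the present paper is the work of Mooney--Savin \cite{MS}, who constructed examples with $n=3$, $m=2$ in which limits of area-minimizing sequences of graphs have large vertical parts. On the positive side, the existence theorems of \cite{Wa,DJX,LZ} impose smallness conditions involving two derivatives of the data.

Two basic questions remain. For which $\Om$, $n$ and $m$ is the problem always solvable? When it is not, are the unsolvable data exceptional, or necessarily large? We answer both.

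\begin{thm}\label{t1}
Let $n\ge3$ and $m\ge2$. For every nonempty bounded open set $\Om\subset\R^n$ there is a smooth map $\phi:\R^n\to\R^m$ such that $R\phi|_{\p\Om}$ is unsolvable for all large $R$. On the unit ball one may take
\begin{equation}\label{cubic}
\phi(x)=\big((1-k^2x_3^2)\,x_1+kx_2x_3,\ \ x_2-kx_1x_3,\ \ 0,\dots,0\big)
\end{equation}
with any $k>\sqrt{n-2}$.
\end{thm}

\begin{cor}\label{c1}
Let $\Om\subset\R^n$ be a bounded connected open set with $C^2$ boundary. All continuous data $\p\Om\to\R^m$ are solvable if and only if either $m=1$ and $\p\Om$ is mean convex, or $n=2$ and $\Om$ is convex.
\end{cor}

Our main result says that in the range of Theorem \ref{t1} it is existence that is exceptional. For $0\le\alpha<1$ let $c^{0,\alpha}(\p\Om;\R^m)$ be the closure in the $C^{0,\alpha}$ norm of the restrictions of smooth maps. This space contains all Lipschitz maps, and for $\alpha=0$ it consists of all continuous maps.

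\begin{thm}\label{t2}
Let $n\ge3$, $m\ge2$, and let $\Om\subset\R^n$ be a bounded open set with $C^2$ boundary. For each $0\le\alpha<1$ the solvable data are nowhere dense in $c^{0,\alpha}(\p\Om;\R^m)$.
\end{thm}

In particular, even on a ball there are smooth unsolvable data of arbitrarily small H\"older norm.

The mechanism is folding. We choose the data so that a part of any solution must lie close to a vertical $n$-plane. Over that plane it is approximated by the graph of a harmonic map, and its projection to $\R^n$ is then modelled on a harmonic map between $n$-dimensional spaces. Such a map can fold in the interior when $n\ge3$, a phenomenon going back to Wood \cite{Wo} and Laugesen \cite{La}. We prove the approximation by the maximum principle alone. Hence it applies to every solution, with no assumption of symmetry, stability or boundary regularity, and it survives uniformly small changes of the data. Two more barriers let us insert the fold into arbitrary data near a single boundary point.

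The restriction $\alpha<1$ cannot be removed.

\begin{thm}\label{t3}
Let $\Om\subset\R^n$ be a bounded open set with $C^2$ boundary and let $m\ge1$. There is $\eps=\eps(\Om,m)>0$ such that every $\phi:\p\Om\to\R^m$ with $\Lip\phi\le\eps$ has a solution that is smooth in $\Om$ and has an area-minimizing graph.
\end{thm}

In \S\ref{S2} we recall the maximum principle for stationary graphs. The folding obstruction is established in \S\ref{S3}, and Theorem \ref{t1} and Corollary \ref{c1} are deduced in \S\ref{S4}. We prove Theorem \ref{t2} in \S\ref{S5} and Theorem \ref{t3} in \S\ref{S6}. The scope of the results is discussed in \S\ref{S7}.

\section{Background on stationary graphs}\label{S2}

\begin{defi}\label{sol}
A \textbf{solution} on a bounded open set $U\subset\R^n$ is a map $u\in C^0(\bar U;\R^m)$, locally Lipschitz in $U$, whose graph is a stationary varifold in $U\times\R^m$.
\end{defi}

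This is the minimal surface system of \cite{LO}. It says that all coordinate functions of $\R^{n+m}$ are weakly harmonic on the graph.

For a $C^2$ function $h$ on $\R^{n+m}$ and an $n$-dimensional subspace $T$ with orthogonal projection $P_T$, set
$$\nabla_Th=P_T\nabla h,\qquad \Delta_Th=\tr(P_TD^2h).$$
The following maximum principle is known (see White \cite{Wh} and Savin \cite{Sa}). We include the short proof.

\begin{lem}\label{mp}
Let $G$ be the support of a stationary integral $n$-varifold in an open subset of $\R^{n+m}$. If $h$ is $C^2$ near $q\in G$ and $h|_G$ has a local maximum at $q$, then there is an $n$-plane $T$ with $\nabla_Th(q)=0$ and $\Delta_Th(q)\le0$.
\end{lem}

\begin{proof}
After subtracting $|z-q|^4$ we may assume that the maximum is strict. Suppose that the conclusion fails. By compactness of the Grassmannian there is $K>0$ such that $K|\nabla_Th|^2+\Delta_Th>0$ for all $T$ in a small ball about $q$. For $\tau$ slightly less than $h(q)$, the field $\xi=(h-\tau)_+^2\nabla h$ vanishes on $G$ near the boundary of this ball, so after a cutoff it is an admissible variation. If $h(q)-\tau\le2/K$, then on $G$
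$$\operatorname{div}_T\xi\ge(h-\tau)_+^2\big(K|\nabla_Th|^2+\Delta_Th\big)\ge0,$$
and the last inequality is strict near $q$. This contradicts stationarity.
\end{proof}

Applying the lemma to an affine function plus $\delta|z|^2$ and letting $\delta\to0$ gives the \emph{convex hull property}: the graph of a solution lies in the convex hull of its boundary.

In \S\S\ref{S3}--\ref{S5} we assume $n\ge3$ and $m\ge2$, and write
$$z=(x,w,\zeta)\in\R^n\times\R^2\times\R^{m-2},\qquad X=(x,\zeta),\qquad x=(x_1,x_2,t),$$
with $t=(t_1,\dots,t_{n-2})$. We identify $\R^2$ with $\mathbb C$ when convenient. For every $n$-plane $T$,
\begin{equation}\label{convex}
\Delta_T|X|^2=2\big(n-|\nabla_Tw|^2\big)\ge2(n-2)\ge2 .
\end{equation}

\section{The folding obstruction}\label{S3}

Fix smooth maps $M,N:\R^{n-2}\to\R^{2\times2}$ such that
\begin{equation}\label{MN}
\Delta M=0,\qquad \det M(0)<0,\qquad \det N>0\ \text{ everywhere}.
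\end{equation}

\begin{pro}\label{fold}
Let $B,c,c'>0$. Let $U_j\subset\R^n$ be bounded open sets, let $\Lambda_j\to\infty$, and let $Y_j(x)=(\mu_jx_1-H_j,\,x_2)$ with $\mu_j\ge1$ and $H_j\in\R$. Then there is no sequence of solutions $u_j=(w_j,\zeta_j)$ on $U_j$ for which, with $\omega_j=w_j/\Lambda_j$, all of the following hold:
\begin{itemize}
\item[(a)] $|x|\le B$ and $|Y_j|\le B$ on $U_j$, and $\{t=0,\ |Y_j|\le c\}\subset U_j$;
\item[(b)] $\sup_{U_j}|\zeta_j|\to0$;
\item[(c)] on $\p U_j\cap\{|Y_j|\le c\}$ one has $|M(t)N(t)-I|\le B|Y_j|$, and $\omega_j-N(t)Y_j\to0$ uniformly;
\item[(d)] on $\p U_j\cap\{|Y_j|>c\}$ one has $|\omega_j|\ge c'$.
\end{itemize}
\end{pro}

\begin{proof}
Suppose that such a sequence exists. We fix a small $\eps\in(0,c'/2)$, then take $j$ large depending on $\eps$, and drop the index. Constants $C,C_1,C_2$ are independent of $\eps$ and $j$. Regard $\omega=w/\Lambda$ and
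$$F=Y-M(t)\,\omega$$
as $\R^2$-valued functions on $\R^{n+m}$. Let $\mathcal K$ be the compact part of the graph over $\bar U$ on which $|\omega|\le2\eps$.

\smallskip
\textbf{Step 1. Boundary values.} At a point of $\mathcal K$ over $\p U$, condition (d) gives $|Y|\le c$. Then (c) gives $|NY|\le3\eps$, so $|Y|\le C\eps$, and
\begin{equation}\label{bdry}
|F|\le|(I-MN)Y|+|M(NY-\omega)|\le C\eps^2 .
\end{equation}

\smallskip
\textbf{Step 2. Interior estimate.} We claim that on the graph over $\bar U$
\begin{equation}\label{int}
|\omega|\le\eps\quad\Longrightarrow\quad|F|\le C\eps^{3/2}.
\end{equation}
We may assume $\Lambda^{-1}\le\eps$. At points of $\mathcal K$ we then have
$$|F|\le C,\qquad|\nabla(M\omega)|+|D^2F|\le C\eps .$$
Let $P_0$ be the orthogonal projection onto the $n$-plane of the variables $(t,w)$. The Hessian of each component of $F$ involves only these variables, and it is trace free because $\Delta M=0$. For any $n$-plane $T$ the matrix $P_0-P_0P_TP_0$ is positive semidefinite, and its trace is $|\nabla_Tx_1|^2+|\nabla_Tx_2|^2+|\nabla_T\zeta|^2$. Since $\mu\ge1$, it follows that on $\mathcal K$
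$$|\Delta_TF|\le C\eps\big(|\nabla_TY|^2+|\nabla_T\zeta|^2\big)\le C\eps\big(|\nabla_TF|^2+|\nabla_T\zeta|^2+\eps^2\big).$$
For small $\eps$ this yields
$$\Delta_T\big(|F|^2+|\zeta|^2\big)=2|\nabla_TF|^2+2|\nabla_T\zeta|^2+2F\cdot\Delta_TF\ge-C_1\eps^3 .$$

Let $q_0$ be a point of the graph with $|\omega(q_0)|\le\eps$, and set
$$h=|F|^2+|\zeta|^2+C_1\eps^3|X|^2-C_2\,\eps^{-2}|\omega-\omega(q_0)|^2,$$
where $C_2$ exceeds the sum of the first three terms on $\mathcal K$. By \eqref{convex},
$$\Delta_Th\ge C_1\eps^3-4C_2\,\eps^{-2}\Lambda^{-2}>0$$
on $\mathcal K$ for every $T$, once $j$ is large. Moreover $h(q_0)\ge0$, while $h<0$ where $|\omega|=2\eps$. By Lemma \ref{mp} the maximum of $h$ on $\mathcal K$ is attained over $\p U$. Using \eqref{bdry} and (b) we get $|F(q_0)|^2\le h(q_0)\le C\eps^3$, which is \eqref{int}.

\smallskip
\textbf{Step 3. Winding numbers.} Choose $t_*$ with $|t_*|=B+1$. Let $Z\subset\R^n$ be the solid cylinder where $|Y|\le c$ and $t$ lies on the segment from $0$ to $t_*$. By (c) and Tietze's theorem, $\omega-NY$ extends from $Z\cap\p U$ to a continuous map $e$ on $Z$, with $\sup|e|\to0$ as $j\to\infty$. Define a continuous map $\hat\omega:Z\to\R^2$ by
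$$\hat\omega=\omega\ \text{ on }Z\cap\bar U,\qquad\hat\omega=NY+e\ \text{ on }Z\setminus U .$$
By \eqref{int} and the smallness of $e$, all zeros of $\hat\omega$ satisfy $|Y|\le C\eps^{3/2}$. So the winding number of $\hat\omega$ along the circle $\{|Y|=\eps^{5/4}\}$ at height $t$, oriented by $Y$, is independent of $t$. The circle at height $t_*$ lies outside $U$, and $\det N(t_*)>0$. Hence this number is $+1$.

The disc $\mathcal D=\{t=0,\ |Y|\le\eps^{5/4}\}$ lies in $U$, and by what was just shown $\omega$ has a zero in it. At a point of $\mathcal D$ with $|\omega|\le\eps$, estimate \eqref{int} gives
$$|\omega|\le C|M(0)\omega|\le C\eps^{5/4}<\eps .$$
As $\mathcal D$ is connected, $|\omega|<\eps$ on all of $\mathcal D$. Therefore
$$|M(0)\omega-Y|\le C\eps^{3/2}<|Y|\quad\text{on }\p\mathcal D,$$
and $M(0)\omega$ has winding number $+1$ there. Since $\det M(0)<0$, the winding number of $\omega$ is $-1$. This is a contradiction.
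\end{proof}

\section{Construction of unsolvable data}\label{S4}

For real numbers $s$ and $D$ let
$$Q(s,D)=\begin{pmatrix}1&-s\\ s&D-s^2\end{pmatrix},\qquad\det Q(s,D)=D .$$
Given $k,b>0$ and a smooth positive function $\tilde D$ on $\R^{n-2}$, define
\begin{equation}\label{def}
\begin{gathered}
D(t)=\frac{k^2(|t|^2-b)}{n-2},\\
M(t)=Q\big(kt_1,D(t)\big),\qquad N(t)=Q\big(kt_1,\tilde D(t)\big)^{-1}.
\end{gathered}
\end{equation}
The function $D-k^2t_1^2$ is harmonic and $D(0)<0$, so \eqref{MN} holds. For any $\rho>0$ we may take $k=1$, $b=\rho^2/2$, and $\tilde D=D$ on $\{|t|\ge\rho\}$. With this choice
\begin{equation}\label{inv}
M(t)N(t)=I\qquad\text{for }|t|\ge\rho .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
We may assume that $\Om$ contains the closed ball of radius $2\rho$ about $0$. Take $M,N$ as in \eqref{inv}, and put
$$Y=(x_1,x_2),\qquad\phi=\big(N(t)Y,\,0\big).$$
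Suppose that $R_j\phi$ is solvable for some $R_j\to\infty$. We apply Proposition \ref{fold} with $U_j=\Om$, $\Lambda_j=R_j$, $Y_j=Y$ and $c=\rho$. Condition (a) is clear, and $\zeta_j=0$ by the convex hull property. On $\p\Om$ we have $\omega_j=NY$, which gives (d). A point of $\p\Om$ with $|Y|\le\rho$ has $|t|\ge\rho$, which gives (c). This is a contradiction.

For the unit ball, take instead $b=1-(n-2)/k^2>0$ and $\tilde D=1$ in \eqref{def}. Then $(NY,0)$ is the map \eqref{cubic}. On the unit sphere $D=1-k^2|Y|^2/(n-2)$, so $|MN-I|\le C|Y|^2$ there. The same argument applies with $c=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
The case $m=1$ is the classical theorem of \cite{JS,BDM}, and the case of convex planar domains is in \cite[\S4]{LO}. A non-convex connected planar $C^2$ domain has negative boundary curvature somewhere, so it carries unsolvable scalar data $f$. Then $(f,0,\dots,0)$ is unsolvable by the convex hull property. All remaining cases are covered by Theorem \ref{t1}.
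\end{proof}

\section{Localization at a boundary point}\label{S5}

This section proves Theorem \ref{t2}. It suffices to approximate a given smooth $\phi$ in $C^{0,\alpha}$ by Lipschitz data, each of which has a $C^0$ neighborhood consisting of unsolvable data.

Choose a point of $\p\Om$ at which $\Om$ touches an enclosing ball. Take it as the origin, with inner normal $e_1$. There are $c_0,C_0>0$ such that
\begin{equation}\label{parab}
\begin{gathered}
x_1\ge c_0|x|^2\quad\text{on }\bar\Om,\\
x\in\Om\quad\text{if $|x|$ is small and }x_1>C_0(x_2^2+|t|^2).
\end{gathered}
\end{equation}
We may assume $\phi(0)=0$. Let $\chi$ be a smooth compactly supported function equal to $1$ near $0$. As $\eta\to0$, the maps
$$\big(1-\chi(x/\eta)\big)\phi+\chi(x/\eta)\,(|x|,0,\dots,0)$$
converge uniformly to $\phi$ with bounded Lipschitz constants, hence in $C^{0,\alpha}$. Fix one of them and write it as $(f,g)$, with $f$ valued in $\mathbb C$ and $g$ in $\R^{m-2}$. Since $f=|x|$ and $g=0$ near the origin, \eqref{parab} provides $L\ge1$ with
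\begin{equation}\label{L}
\re f+Lx_1\ge|(x,g)|,\qquad|g|\le Lx_1\qquad\text{on }\p\Om .
\end{equation}

Take $M,N$ as in \eqref{inv} with $\rho=1$. The function $N(t)Y$ on $\R^2\times\R^{n-2}$ has a smooth complex logarithm on the half-space $\{Y_1>0\}$. Multiplying this logarithm by a cutoff function of $Y_1$ and exponentiating, we obtain a smooth function $\Theta(Y,t)\in\mathbb C$ with
$$\Theta=N(t)Y\ \text{ for }Y_1\le1,\qquad\Theta=1\ \text{ for }Y_1\ge2,\qquad\Theta\ne0\ \text{ for }Y\ne0 .$$
Let $H=2C_0+2$. For small $r>0$ put $a=r\log^2(1/r)$ and
$$\Theta_r(x)=\Theta\Big(\Big(\frac{x_1}{r^2}-H,\frac{x_2}{r}\Big),\frac tr\Big),\qquad\phi_r=\big(f+a(\Theta_r-1),\,g\big).$$
On $\p\Om$ the function $\Theta_r-1$ vanishes outside the cap
$$\Sigma_r=\p\Om\cap\{x_1\le(H+2)r^2\}.$$
On this cap $|x|\le B_0r$, where $B_0^2=(H+2)/c_0$, and the tangential gradient of $x_1$ is $O(r)$. So $\Theta_r$ is uniformly bounded on $\p\Om$ and has Lipschitz constant $O(1/r)$ there. Consequently
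$$\|\phi_r-(f,g)\|_{C^{0,\alpha}}\le Ca\,r^{-\alpha}\longrightarrow0\qquad\text{as }r\to0 .$$
Theorem \ref{t2} therefore follows from the next statement.

\begin{pro}\label{loc}
For all small $r$, no continuous data within uniform distance $r^2$ of $\phi_r$ are solvable.
\end{pro}

\begin{proof}
Suppose that solutions exist along a sequence $r\to0$. After adding $a$ to the first component, they are solutions $u=(w,\zeta)$ with
$$|w-f-a\Theta_r|\le r^2,\qquad|\zeta-g|\le r^2\qquad\text{on }\p\Om .$$
By \eqref{L} and the convex hull property,
\begin{equation}\label{zeta}
|\zeta|\le Lx_1+r^2\qquad\text{on }\bar\Om .
\end{equation}
Set
$$v=\re w+Lx_1,\qquad\theta=|\nabla v|^{-2}=\frac1{1+L^2},\qquad\varrho=(B_0+1)r .$$
For small $r$ the boundary of the graph satisfies
\begin{equation}\label{two}
|X|<\varrho\ \text{ over }\Sigma_r,\qquad v\ge|X|+a-2r^2\ \text{ over }\p\Om\setminus\Sigma_r .
\end{equation}

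\smallskip
\textbf{Step 1.} \emph{On the graph, $v\le3a/4$ implies $|X|\le\varrho$.}

We use a barrier in the spirit of Finn's catenoid comparison \cite{F}. Choose $\gamma>1$ with $(\gamma-1)/\gamma<\theta$, and let $\beta(s)=(1+s_+^4)^{\gamma/4}$. As $s\to\infty$ we have $\beta\beta''/(\beta')^2\to(\gamma-1)/\gamma$. Hence there is $K>0$, independent of $r$, with $\beta\beta''<\theta\max\{(\beta')^2,K^2\theta\}$ on $\R$. The nondecreasing function
$$\psi(v)=\varrho\,\beta\Big(\frac{v-3a/4}{K\varrho}\Big)$$
then satisfies
\begin{equation}\label{psi}
\psi\psi''<\theta\max\{(\psi')^2,\theta\}.
\end{equation}
It is enough to show that $|X|\le\psi(v)$ on the graph.

This inequality holds strictly on the boundary. Over $\Sigma_r$ it follows from \eqref{two}. Over $\p\Om\setminus\Sigma_r$ we have $v-3a/4\ge|X|+a/8$, and therefore
$$\psi(v)\ge\frac{|X|}{K}\Big(\frac{a}{8K\varrho}\Big)^{\gamma-1}>|X|$$
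for small $r$, because $a/r\to\infty$.

Let $\lambda\ge0$ be the least number such that $h=|X|-\psi(v+\lambda)\le0$ on the graph, and suppose $\lambda>0$. Then $h$ attains the value $0$ at an interior point of the graph. At this point $|X|=\psi>0$, and Lemma \ref{mp} gives an $n$-plane $T$ with $\nabla_Th=0$ and $\Delta_Th\le0$.

Let $W$ be the three-dimensional space spanned by $\nabla|X|$ and the $w$-plane, so that $D^2|X|=P_{W^\perp}/|X|$. We have
$$\nabla h=\nabla|X|-\psi'\cdot(\nabla\re w+Le_1)\ne0,\qquad|P_{W^\perp}\nabla h|\le L\psi'\le L|P_W\nabla h| .$$
Thus the unit vector $\nu=\nabla h/|\nabla h|$ satisfies $|P_W\nu|^2\ge\theta$. Since $T\perp\nu$, we get $\tr(P_TP_W)\le3-\theta$, and so
$$\Delta_T|X|\ge\frac{n-3+\theta}{|X|}\ge\frac\theta\psi .$$
On the other hand, $\psi'\nabla_Tv=\nabla_T|X|$ and $|\nabla v|^2=1/\theta$ imply
$$|\nabla_Tv|^2\le1/\max\{(\psi')^2,\theta\}.$$
By \eqref{psi} we obtain $\Delta_Th=\Delta_T|X|-\psi''|\nabla_Tv|^2>0$, a contradiction. Hence $\lambda=0$.

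\smallskip
\textbf{Step 2.} \emph{On the graph, $v\le a/2$ implies $x_1\le(H+3)r^2$.}

Let $\kappa=\sqrt\theta/(4\varrho)$ and $J=e^{\kappa(v-3a/4)}(2\varrho^2-|X|^2)$. Consider the part of the graph where $v\le3a/4$. There Step 1 and \eqref{convex} give, for every $T$,
$$e^{-\kappa(v-3a/4)}\Delta_TJ\le\frac{2\kappa^2\varrho^2}{\theta}+\frac{4\kappa\varrho}{\sqrt\theta}-2=\frac18+1-2<0 .$$
By Lemma \ref{mp} and \eqref{two}, the maximum of $x_1-J/\varrho$ on this part is attained where $v=3a/4$ or over $\Sigma_r$. It is at most $0$ in the first case and at most $(H+2)r^2$ in the second. So for $v\le a/2$,
$$x_1\le(H+2)r^2+2\varrho\,e^{-\kappa a/4}.$$
The last term is smaller than $r^2$ for small $r$, since $\kappa a$ is a fixed positive multiple of $\log^2(1/r)$.

\smallskip
\textbf{Step 3.} We apply Proposition \ref{fold} to the solutions $r^{-1}u(r\,\cdot)$ on
$$U_r=r^{-1}\big(\Om\cap\{x_1<(H+4)r^2\}\big),$$
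with $\Lambda=a/r$, $c=1$ and, in the rescaled coordinates, $Y=(x_1/r-H,\,x_2)$. Note that $\omega=w(r\,\cdot)/a$.

By \eqref{parab}, $x$ and $Y$ are uniformly bounded on $U_r$, and $U_r$ contains $\{|t|\le1,\ |Y|\le1\}$. This gives (a). It also shows that $MN=I$ on $\p U_r\cap\{|Y|\le1\}$. Condition (b) follows from \eqref{zeta}.

On the part of $\p U_r$ that comes from $\p\Om$ we have $\omega=\Theta(Y,t)+O(r/a)$. This gives (c). It also gives (d) on that part, because $(Y,t)$ ranges in a fixed compact set and $\Theta\ne0$ for $Y\ne0$. On the rest of $\p U_r$ we have $Y_1=4$. There Step 2 gives $v>a/2$ before rescaling, and so $|\omega|\ge1/4$.

Thus (a)--(d) all hold, which is impossible.
\end{proof}

\section{Existence for small Lipschitz data}\label{S6}

We now prove Theorem \ref{t3}. Besides standard facts on minimizing currents \cite{Si}, we use two results of Allard.
\begin{itemize}
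\item[(A1)] (\cite{A1}) Stationary integral varifolds that converge as measures to a smooth submanifold of multiplicity one are eventually smooth on compact subsets, and converge smoothly there. Moreover, there is $\eta=\eta(n,m)>0$ such that a nonzero stationary integral $n$-varifold in $\R^{n+m}$ with density at most $1+2\eta$ at infinity is a plane of multiplicity one.
\item[(A2)] (\cite[3.2]{A2}) Let $E$ be an $(n-1)$-dimensional subspace. If an integral $n$-varifold in $\R^{n+m}$ is stationary away from $E$, then its sum with its image under $P_E-P_{E^\perp}$ is stationary in $\R^{n+m}$.
\end{itemize}

Let $\phi_j$ be any sequence of data with $\Lip\phi_j\to0$. It suffices to prove the conclusion of the theorem for all large $j$. Extend $\phi_j$ to $\R^n$ with the same Lipschitz constant, and normalize it to vanish at a fixed point. Let $\Gamma_j$ be the oriented boundary of its graph over $\Om$. Let $S_j$ be a mass-minimizing integral current with boundary $\Gamma_j$, and put $G_j=\spt S_j$.

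By the convex hull property and the constancy theorem, $S_j$ converges to $\Om\times\{0\}$. Comparison with the graph of $\phi_j$ shows that the masses converge too. By monotonicity and (A1), $G_j\to\bar\Om\times\{0\}$ in Hausdorff distance, and smoothly away from $\p\Om\times\{0\}$. The difficulty is that $G_j$ may turn slowly and become almost vertical near $\Gamma_j$. We show that it never turns past the vertical.

For $p\in\p\Om$ with inner unit normal $\nu_p$, let $\ell_p(z)=\langle x-p,\nu_p\rangle$. Let $B_j(p,s)$ be the closed ball of radius $s$ about $(p,\phi_j(p))$, and set
$$A_j(p,s)=\max_{G_j\cap B_j(p,s)}|\ell_p| .$$
A \emph{scale} is a number $s=2^{-i}s_0$ with $i=0,1,2,\dots$. We call it \emph{good} for $S_j$ if, for all $p\in\p\Om$,
\begin{gather}
\|S_j\|\big(B_j(p,s)\big)\le\big(\tfrac12+\eta\big)|\mathbb B^n|\,s^n,\label{g1}\\
\max_{G_j\cap B_j(p,s)}\ell_p=A_j(p,s)\ge\tfrac13A_j(p,2s).\label{g2}
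\end{gather}
Here $\mathbb B^n$ is the unit ball of $\R^n$. We fix $s_0$ small in terms of $\Om$ and $\eta$. The convergence above then shows that each fixed scale is good for large $j$, and that $A_j(p,s_0)\ge s_0/2$ for all $p$ and large $j$.

\begin{lem}\label{blow}
Along a subsequence, let $p_j\in\p\Om$, and let $s_j\to0$ be scales such that all scales in $[2s_j,s_0]$ are good for $S_j$. Move $(p_j,\phi_j(p_j))$ to the origin, rotate $\R^n$ so that $\nu_{p_j}=e_1$, and dilate by $1/s_j$. Then the following hold along a further subsequence.

The currents and their mass measures converge to a half-plane $P$ of multiplicity one bounded by $E=\{x_1=0\}\times\{0\}$. The supports converge locally in Hausdorff distance, and smoothly away from $E$. On the supports, the linear functions
$$f_j=\frac{s_j\,x_1}{A_j(p_j,2s_j)}$$
converge to $\frac12\dist(\cdot,E)$ locally uniformly, and smoothly away from $E$.
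\end{lem}

\begin{proof}
We keep the notation $S_j,G_j,\Gamma_j$ for the rescaled objects. On any fixed ball, subtracting $\phi_j$ and flattening $\p\Om$ carries $\Gamma_j$ to $E$. These maps converge to the identity, and their bi-Lipschitz constants tend to $1$. The images of $S_j$ have boundary $E$, have bounded mass by \eqref{g1}, and minimize mass up to a factor tending to $1$. The usual comparison argument for limits of minimizers \cite[\S34]{Si} therefore gives a minimizing limit $S$ with boundary $E$, together with convergence of the mass measures.

By \eqref{g1}, $S$ has density at most $\frac12+\eta$ at infinity. By (A2) and (A1), the sum of its varifold and the reflected varifold is a plane $\Pi\supset E$ of multiplicity one. By the constancy theorem $S$ is a half-plane $P\subset\Pi$. The statements about supports follow from monotonicity and (A1).

Iterating \eqref{g2} gives $|f_j|\le3^i$ on $G_j\cap\{|z|\le2^{i+1}\}$ for each fixed $i\ge0$ and large $j$. It also gives $A_j(p_j,2s_j)\ge c\,s_j^{\log_23}$ with $c>0$ independent of $j$. Since $|\ell_p|\le C|x-p|^2$ on $\p\Om$ and $\log_23<2$, it follows that $f_j\to0$ locally uniformly on $\Gamma_j$. Linear functions are harmonic on minimal submanifolds. So a subsequence of $f_j$ converges smoothly away from $E$ to a harmonic function $f$ on $P\setminus E$, with $|f|\le C(1+|z|)^{\log_23}$.

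To control $f_j$ near $E$, use orthogonal coordinates $z=(e,d,\xi)\in E\times\R\times\Pi^\perp$ in which $P=\{d\ge0,\ \xi=0\}$. For $e_0\in E$ let
$$\Psi=|e-e_0|^2-n(d^2+|\xi|^2)+(n+1)d .$$
Then $\Delta_T\Psi\le2(n-1)-2n<0$ for every $n$-plane $T$. Let $\mathcal B$ be the closed unit ball about $e_0$. On $P\cap\mathcal B$ we have $\Psi\ge|z-e_0|^2$. Let $C_*>0$ be a uniform bound for $|f_j|$ on $G_j\cap\mathcal B$. By Lemma \ref{mp}, the maximum of $\pm f_j-2C_*\Psi$ on $G_j\cap\mathcal B$ is attained on $\p\mathcal B$ or on $\Gamma_j$. Hence
$$|f_j|\le2C_*\Psi+o(1)\qquad\text{on }G_j\cap\mathcal B .$$
It follows that $f$ extends continuously by zero to $E$, and that the convergence is locally uniform up to $E$.

By odd reflection and Liouville's theorem, $f$ is a constant multiple of $d$. By \eqref{g2} at the scale $2s_j$, its maximum on $P\cap\{|z|\le2\}$ is $1$. Thus $f=d/2$.
\end{proof}

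\begin{proof}[Proof of Theorem \ref{t3}]
First, for large $j$ all scales are good. Otherwise, along a subsequence, let $s_j$ be the largest scale that is not good, and let $p_j$ be a point where \eqref{g1} or \eqref{g2} fails. Then $s_j\to0$, and Lemma \ref{blow} applies. In the rescaled unit ball the mass ratio tends to $\frac12$, the maximum of $f_j$ tends to $\frac12$, and the maximum of $-f_j$ tends to $0$. So \eqref{g1} and \eqref{g2} hold at $(p_j,s_j)$ for large $j$, a contradiction.

Let $\pi:\R^{n+m}\to\R^n$ be the projection. We claim that, for large $j$, the current $S_j$ is smooth with multiplicity one on $G_j\setminus\Gamma_j$, and $\pi$ is an orientation-preserving local diffeomorphism there. Suppose that this fails at points $z_j$ along a subsequence. By the smooth convergence to $\Om\times\{0\}$, we have $\dist(z_j,\Gamma_j)\to0$. Let $(p_j,\phi_j(p_j))$ be a point of $\Gamma_j$ nearest to $z_j$, and let $s_j$ be the scale with $s_j\le\dist(z_j,\Gamma_j)<2s_j$.

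After the rescaling of Lemma \ref{blow}, a subsequence of $z_j$ converges to a point of $P\setminus E$. Near this point $S_j$ is smooth with multiplicity one, and $(f_j,x_2,\dots,x_n)$ converges smoothly to $(d/2,x_2,\dots,x_n)$. The latter map takes $P$ linearly onto $\{x_1\ge0\}$ and is the identity on $E$, so it preserves orientation. As $f_j$ is a positive multiple of $x_1$, the map $\pi$ is an orientation-preserving local diffeomorphism at $z_j$ for large $j$. This proves the claim.

By the constancy theorem $\pi_\#S_j=[\![\Om]\!]$. Hence almost every point of $\Om$ has exactly one preimage in $G_j\setminus\Gamma_j$, and almost every point outside $\Om$ has none. Since $\pi$ is a local diffeomorphism, it maps $G_j\setminus\Gamma_j$ injectively into $\Om$. It is onto, because $\bar\Om\subset\pi(G_j)$ and $\pi(\Gamma_j)=\p\Om$. So $G_j$ is the graph of a map $u_j$ on $\bar\Om$ that is smooth in $\Om$ and equals $\phi_j$ on $\p\Om$. This map is continuous because $G_j$ is compact.
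\end{proof}

\section{Some remarks on non-existence}\label{S7}

The fold is easy to see on the three-dimensional ball. Take $k=2$ in \eqref{cubic}. Then
$$M(x_3)=\begin{pmatrix}1&-2x_3\\ 2x_3&-3\end{pmatrix},\qquad\det M=4x_3^2-3 .$$
For large $R$, estimate \eqref{int} forces the level sets of a solution near the $x_3$-axis to follow the straight lines $(x_1,x_2)=M(x_3)\,\omega$. These lines sweep out a neighborhood of the axis with one orientation near the poles and with the opposite orientation near the center. The level sets of a continuous map cannot do this.

In \S\S\ref{S3}--\ref{S5} we used only the continuity of $u$ and the conclusion of Lemma \ref{mp}. Theorems \ref{t1} and \ref{t2} therefore also exclude every continuous map whose graph is the support of a stationary integral varifold, and every viscosity solution in the sense of \cite{Sa}. In particular, for smooth data in the open dense set given by Theorem \ref{t2}, no area-minimizing current spanning the boundary graph is the graph of a continuous map on $\bar\Om$.

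Our arguments do not apply to Lipschitz maps that are critical only for outer variations, whose relation to Definition \ref{sol} is the subject of \cite[Conjecture 2.1]{LO} (see \cite{HMT}). They also leave open whether a Lipschitz solution in codimension two can be singular.

\begin{thebibliography}{99}
\bibitem{A1} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{A2} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.
\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. 32 (1969), 255--267.
\bibitem{DJX} Q. Ding, J. Jost and Y. L. Xin, \emph{Existence and non-existence of minimal graphs}, arXiv:1701.01674.
\bibitem{F} R. Finn, \emph{Remarks relevant to minimal surfaces, and to surfaces of prescribed mean curvature}, J. Analyse Math. 14 (1965), 139--160.
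\bibitem{HMT} J. Hirsch, C. Mooney and R. Tione, \emph{On the Lawson--Osserman conjecture}, arXiv:2308.04997.
\bibitem{JS} H. Jenkins and J. Serrin, \emph{The Dirichlet problem for the minimal surface equation in higher dimensions}, J. Reine Angew. Math. 229 (1968), 170--187.
\bibitem{La} R. S. Laugesen, \emph{Injectivity can fail for higher-dimensional harmonic extensions}, Complex Variables Theory Appl. 28 (1996), 357--369.
\bibitem{LO} H. B. Lawson, Jr. and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977), 1--17.
\bibitem{LZ} C. Li and H. Zhou, \emph{The Dirichlet problem for the minimal surface system on smooth domains}, arXiv:2506.23245.
\bibitem{MS} C. Mooney and O. Savin, \emph{Solutions to the minimal surface system with large singular sets}, arXiv:2411.14376.
\bibitem{NZ} Z. Nie and Y. Zhang, \emph{On instability of Type (II) Lawson--Osserman cones}, arXiv:2003.13286.
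\bibitem{Sa} O. Savin, \emph{Viscosity solutions and the minimal surface system}, arXiv:1705.07948.
\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. 3, Australian National University, 1983.
\bibitem{Wa} M.-T. Wang, \emph{The Dirichlet problem for the minimal surface system in arbitrary codimension}, arXiv:math/0209175.
\bibitem{Wh} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, arXiv:0906.0189.
\bibitem{Wi} G. H. Williams, \emph{The Dirichlet problem for the minimal surface equation with Lipschitz continuous boundary data}, J. Reine Angew. Math. 354 (1984), 123--140.
\bibitem{Wo} J. C. Wood, \emph{Lewy's theorem fails in higher dimensions}, Math. Scand. 69 (1991), 166.
\bibitem{XYZ} X. Xu, L. Yang and Y. Zhang, \emph{Dirichlet boundary values on Euclidean balls with infinitely many solutions for the minimal surface system}, arXiv:1905.08532.
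\bibitem{Z} Y. Zhang, \emph{On the non-existence of solutions of the Dirichlet problem for the minimal surface system}, arXiv:1812.11553.
\end{thebibliography}

\end{document}
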